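\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,float,cite,algorithmic}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{DFT/DCT, transposition, and integer multiplication\\
in $O(n\log^{1/2+\varepsilon}n)$ steps on a Turing machine}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fixed $\varepsilon>0$, we give a deterministic multitape Turing machine that multiplies two $n$-bit integers in $O(n\log^{1/2+\varepsilon}n)$ steps. The same bound, with $n=Np$, holds for the discrete Fourier, cosine, and sine transforms (DFT, DCT, and DST) of any length $N$, computed to $p\geq\log_2N$ bits. It includes the arithmetic, the generation of constants, and all movement of data. The best previous exponents of the logarithm in this model were just below $1$. The exponent $1/2$ was known for arithmetic operation counts, in which permuting the data is free. Our main step is to reach it for data movement itself: a square matrix occupying $n$ bits can be transposed on tapes in $O(n\log^{1/2+\varepsilon}n)$ steps. This is derived from a recursion that solves $m$ subproblems with about $\sqrt m$ calls on linear combinations of the data. The algorithms for the Walsh--Hadamard transform, for multiplication, and for the DFT and DCT follow in turn.
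\end{abstract}

\section{Introduction}

This paper concerns the cost of Fourier and cosine transforms when moving the data is charged along with the arithmetic. We work on a deterministic Turing machine with finitely many one-dimensional tapes, the usual model for bit complexity, and we lower the exponent of the logarithm in the running time from nearly $1$ to any number above $1/2$. The gain comes from a new recursive algorithm for matrix transposition. The same recursion then computes the Walsh--Hadamard transform (WHT), from which we obtain integer multiplication and the DFT, DCT, and DST.

For decades, progress on the arithmetic count of these transforms was confined to the constant in front of $N\log_2N$. Shao and Johnson \cite{Shao} lowered it from $2$ to $17/9$ for the DCT-II, using the fast Fourier transform (FFT) of \cite{JF}, and Alman and Rao \cite{AR} improved the FFT again. Shao and Johnson stressed that the minimal count was unknown, and also that running time often depends on things other than arithmetic. The first issue was settled in 2026, up to a constant factor. After an initial power saving in the logarithm \cite{OAIdft}, OpenAI proved the bounds $\Omega(N\sqrt{\log N})$ and $O(N\log^{1/2+\varepsilon}N)$ for linear circuits \cite{OAIexp}. Alman attained $O(N\sqrt{\log N})$, both for circuits and for a random-access machine with exact arithmetic \cite{Alman1,Alman2}. (We follow the account of these results by Ye \cite{Ye}, who determined the tradeoff with depth.)

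On tapes, the cost of the DFT is governed by that of integer multiplication, whose history is summarized in Table~\ref{tab:history}. The $n\log n$ bound was first beaten in \cite{OAImult}, by $2^{-182}$ in the exponent. The largest later savings that we have seen reported are about $0.003$, for conditional constructions \cite{YaoLiu}. We prove the following.

\smallskip
\noindent\textbf{Theorem.} \emph{For every $\varepsilon>0$, there is a deterministic multitape Turing machine that performs each of the following tasks in}
\begin{equation}
O\bigl(n\log^{1/2+\varepsilon}n\bigr)\label{eq:main}
\end{equation}
\emph{steps:}
\begin{enumerate}
\item \emph{transpose a square matrix, with entries of equal length, stored row by row in $n$ bits;}
\item \emph{multiply two $n$-bit integers;}
\item \emph{compute the DFT, DCT, or DST of $N\geq2$ numbers of modulus at most $1$, given with $p\geq\log_2N$ fractional bits, with error at most $2^{-p}$ in every output, where $n=Np$.}
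\end{enumerate}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|}
\hline
Algorithm & Order of the step count\\
\hline\hline
Sch\"onhage and Strassen \cite{SS} & $n\log n\log\log n$\\ \hline
F\"urer \cite{Furer} & $n\log n\,2^{O(\log^*n)}$\\ \hline
Harvey and van der Hoeven \cite{HH} & $n\log n$\\ \hline
OpenAI \cite{OAImult} & $n(\log n)^{1-2^{-182}}$\\ \hline
New algorithm & $n(\log n)^{1/2+\varepsilon}$\\ \hline
\end{tabular}
\caption{\label{tab:history}Multiplication of $n$-bit integers on a multitape Turing machine}
\end{table}

One cannot obtain (\ref{eq:main}) simply by running the known circuits on tapes. Their wires permute the data for free, whereas a single transposition takes a logarithmic number of passes by the classical method, and only slightly fewer by that of \cite{OAImult}. Nor is transposition incidental to the problem, since it reduces to integer multiplication \cite{HHtr}.

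Our overall plan is that of \cite{OAImult}: one fixed linear network speeds up transposition, a second speeds up butterflies, and bitwise operations on addresses are simulated by integer additions with guard bits. As there, the saving rests on two low-rank matrices in different characteristics, of a kind going back to \cite{FW,Alon}. The square root has the same origin as in the circuit results \cite{OAIexp,Alman1,Ye}. Commutators make long sums of operators cheap, and a product of $m$ commuting involutions reduces to polynomials of degree about $\sqrt m$ (compare \cite[Lemmas 15.2 and 15.3]{Ye}). We add two things. The first is a construction with this square-root saving that works in characteristic two and needs, apart from its recursive calls, only rearrangements that a tape performs in linear time. The second is a reduction from cyclic convolution to the WHT that loses only a power of $\log\log n$, reindexing included.

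In what follows, we first review how the transforms reduce to multiplication and what a tape can do in linear time. We then construct the scheme for sharing recursive calls, apply it to transposition and to the WHT, and finally derive the multiplication algorithm. The proofs do not depend on any of the results of 2026. We prove no lower bound for Turing machines, and the constant in (\ref{eq:main}) is far too large for practical use.

\section{DFT and DCT in terms of multiplication\label{sec:dft}}

We begin by recalling why part 2 of the theorem implies part 3 \cite{Bluestein,Schoenhage}. Let $\omega_N=e^{-2\pi i/N}$ and $\chi_j=\omega_{2N}^{j^2}$. The DFT is a convolution:
\begin{equation}
\sum_{j=0}^{N-1}x_j\omega_N^{jk}=\chi_k\sum_{j=0}^{N-1}(x_j\chi_j)\,\chi_{k-j}^{-1}.\label{eq:bluestein}
\end{equation}
We evaluate it with $p'=4p+O(1)$ fractional bits.

Power series give $\chi_1$ to $O(\log N)$ bits in $(\log N)^{O(1)}$ steps. Newton's iteration for $z^{2N}=1$, with doubling precision, refines this to $p'$ bits for the price of $O(\log N)$ multiplications of $p'$-bit numbers. Another $O(N)$ such multiplications give all the $\chi_j$, by $\chi_{j+1}=\chi_j\chi_1^{2j+1}$, and all the $x_j\chi_j$, with errors $O(N^22^{-p'})$. The inverses $\chi_j^{-1}$ are complex conjugates.

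The convolution of the rounded sequences is computed exactly. We separate real, imaginary, positive, and negative parts, pack each sequence into an integer with $O(p)$ bits per term, and perform $O(1)$ multiplications of $O(Np)$-bit integers. After the last multiplication by $\chi_k$, the error is $O(N^32^{-p'})$, which is at most $2^{-p}$ because $N\leq2^p$. The total time is (\ref{eq:main}).

The DCT-II is
\[
2\sum_{j=0}^{N-1}x_j\cos\Bigl[\frac{\pi}{N}\Bigl(j+\frac12\Bigr)k\Bigr]
=2\Re\sum_{j=0}^{N-1}x_j\omega_{4N}^{(2j+1)k},
\]
so it is read off from a DFT of length $4N$ after zeros are inserted. Every other type of DCT or DST is likewise the real or imaginary part of a DFT of length $O(N)$, with inputs and outputs in arithmetic progressions, up to normalization. It therefore remains to prove parts 1 and 2.

\section{Arrays on tapes\label{sec:tapes}}

Fix $\theta$ with $1/2<\theta<1/2+\varepsilon$. ``Bounded'' quantities, implied constants, and the number of tapes may depend on $\theta$.

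An \emph{array} is a list of records of equal length, stored in lexicographic order of their addresses. An address is a tuple of a bounded number of \emph{indices}, the most significant first. An index of \emph{size} $Q$ ranges over $0,\ldots,Q-1$. Merging adjacent indices, or cutting an index of size $Q_1Q_2$ into two, moves no data. The \emph{volume} $V$ is the total number of bits. An assignment to an index, such as $y\leftarrow y+x$, means that every record is moved to its new address.

A scan can keep track of the current address with one binary counter per index, at constant amortized cost per record. Hence the following operations take $O(V)$ steps.

(S1) We can add two arrays record by record. We can enlarge an index by a bounded factor, inserting zero records, or undo this. We can split an array according to the residue of an index modulo a constant, or merge the parts. In particular, we can exchange two indices of equal bounded size, by splitting on both and merging in the other order.

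(S2) We can perform $y\leftarrow\pm y+f\bmod Q$ on an index $y$ of size $Q$, if $f$ depends only on \emph{more significant} indices. Indeed, fixing those indices selects a contiguous block made of $Q$ equal sub-blocks. Their order is rotated, after being reversed if the sign is negative, by copying through a work tape. We require that computing $f$ take time at most proportional to the length of one block.

Each recursive routine below holds a bounded number of arrays of volume $O(V)$ and makes a bounded number of calls. Before a call it pushes these arrays and their index sizes onto a stack tape, and afterwards it pops them. This costs $O(V)$, as does all arithmetic on index sizes. Thus a fixed number of tapes suffices, and a call never passes over the data of its callers.

\section{Sharing recursive calls\label{sec:share}}

In this section we show how $m$ operations, each about as hard as one recursive call, can be performed together with little more than $\sqrt m$ calls. The argument is purely algebraic.

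\subsection{Two matrices of low rank}

Let $q\geq2$ be a power of two, and put
\[
m=q^{2q^2},\qquad r=2q^{4q}=2m^{2/q}.
\]
Identify $1,\ldots,m$ with the strings of length $q^2$ over an alphabet of $q^2$ letters, and let $\delta_{ij}$ be the Hamming distance between strings $i$ and $j$. In the manner of \cite{FW,Alon}, define
\begin{align*}
\Gamma_{ij}&=\prod_{a=1}^{q}\Bigl(1-\frac{\delta_{ij}}{aq}\Bigr)\in\mathbb{Q},\\
\Gamma'_{ij}&=\binom{\delta_{ij}+q-1}{q-1}\bmod2\;\in\F_2.
\end{align*}
Both matrices are symmetric with unit diagonal. By Lucas's theorem, $\Gamma'_{ij}=1$ exactly when $q$ divides $\delta_{ij}$. Since $\delta_{ij}\leq q^2$,
\begin{equation}
i\neq j\quad\Longrightarrow\quad\Gamma_{ij}=0\ \text{ or }\ \Gamma'_{ij}=0.\label{eq:either}
\end{equation}

A \emph{pattern} is a choice of $e\leq q$ positions and of a letter at each. There are at most $\sum_{e\leq q}q^{4e}\leq r$ patterns. Let $v_j\in\{0,1\}^r$ record which patterns string $j$ matches. The number of patterns with $e$ positions matched by both $i$ and $j$ is $\binom{q^2-\delta_{ij}}{e}$. Every integer-valued polynomial of degree at most $q$ in $\delta_{ij}$ is an integer combination of these binomial coefficients. This applies to $q!\,q^q\,\Gamma_{ij}$ and to the binomial coefficient defining $\Gamma'_{ij}$. Weighting the coordinates of $v_i$ accordingly, we obtain
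\begin{equation}
\Gamma_{ij}=u_i\cdot v_j,\qquad\Gamma'_{ij}=u'_i\cdot v_j,\label{eq:factor}
\end{equation}
where $u'_i\in\F_2^r$, and $u_i\in\mathbb{Q}^r$ has no prime larger than $q$ in its denominators.

\subsection{Programs and their cost}

Let $E$ be a vector space of arrays of one shape, over a field $\mathbb{K}$. Some linear operators on $E$ are designated \emph{free}, and some others are \emph{calls}. A \emph{program} is a fixed sequence of steps on $E$-valued variables. Each step forms a linear combination of earlier variables with constant coefficients, or applies a free operator or a call to one variable.

Let $\Phi$ be a matrix whose entries are operators on $E$. We say that $\Phi$ has \emph{cost} at most $c$ if, for some $J\geq1$, a program applies $I_J\otimes\Phi$ with at most $cJ$ calls. Scalar matrices cost nothing, and a submatrix costs no more than the whole. By taking a common multiple of the values of $J$, we see that cost is subadditive under sums and products. Also, $\Phi$ has cost at most $c$ if and only if $I_s\otimes\Phi$ has cost at most $sc$.

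Suppose that we have operators
\[
R_i=A_i^{(1)}A_i^{(2)}A_i^{(3)}A_i^{(4)},\qquad i=1,\ldots,m,
\]
with three properties.

(A1) The $R_i$ commute with one another, and $R_i^2=I$.

(A2) For each $k$ we have $A_i^{(k)}=G_k^{-1}F_i^{(k)}G_k$, where the $F_i^{(k)}$ are free, and $G_k$ and $G_k^{-1}$ each take at most $r$ calls.

(A3) There is a matrix $\Omega_{ij}=\phi_i\cdot\psi_j$, with $\phi_i,\psi_j\in\mathbb{K}^r$ and $\Omega_{ii}=1$, such that every $A_i^{(k)}$ commutes with every $A_j^{(l)}$ whenever $i\neq j$ and $\Omega_{ij}\neq0$.

We will show that \emph{the product $R_1\cdots R_m$ then has cost at most}
\begin{equation}
c=O\bigl(r^3\sqrt{m\log m}\bigr),\label{eq:cost}
\end{equation}
with an absolute implied constant. The program and its $J$ will depend only on $m$ and on the vectors $\phi_i,\psi_j$, and its coefficients will be fixed integer polynomials in the entries of these vectors. We proceed from sums, through polynomials of low degree, to the full product.

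\subsection{Sums}

Say that a family $(A_i)$ has \emph{rate} $\alpha$ if $\sum_iM_i\otimes A_i$ has cost at most $\alpha s$, for every $s$ and all $s\times s$ scalar matrices $M_i$. Each of the four families in (A2) has rate $2r$, because
\[
\sum_iM_i\otimes G^{-1}F_iG=(I_s\otimes G^{-1})\Bigl(\sum_iM_i\otimes F_i\Bigr)(I_s\otimes G).
\]

Now let $(A_i)$ and $(B_i)$ have rate $\alpha$, and suppose that $A_iB_j=B_jA_i$ whenever $i\neq j$ and $\Omega_{ij}\neq0$. Then \emph{$(A_iB_i)$ has rate $8r\alpha$}. To see this, take the Jordan--Wigner matrices of order $2^m$,
\[
a_i=\sm100{-1}^{\otimes(i-1)}\otimes\sm0100\otimes I_2^{\otimes(m-i)},\qquad\hat a_i=a_i^{\mathrm T}a_i.
\]
They satisfy
\[
a_ia_i^{\mathrm T}+a_i^{\mathrm T}a_i=I,\qquad a_i\hat a_i=a_i,\qquad\hat a_ia_i=0.
\]
For $i\neq j$, the matrix $a_i$ anticommutes with $a_j^{\mathrm T}$ and commutes with $\hat a_j$. For $k=1,\ldots,r$, put
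\[
\Phi_k=\sum_i\phi_{i,k}\,a_i\otimes M_i\otimes A_i,\quad
\Psi_k=\sum_j\psi_{j,k}\,\hat a_j\otimes I_s\otimes B_j.
\]
Each has cost at most $\alpha2^ms$. In $\Theta=\sum_k(\Phi_k\Psi_k-\Psi_k\Phi_k)$, the pair $(i,j)$ contributes
\[
\Omega_{ij}\bigl(a_i\hat a_j\otimes M_i\otimes A_iB_j-\hat a_ja_i\otimes M_i\otimes B_jA_i\bigr).
\]
For $i\neq j$, one of the two factors vanishes. Hence $\Theta=\sum_ia_i\otimes M_i\otimes A_iB_i$. With the scalar matrix $\partial=\sum_ja_j^{\mathrm T}\otimes I_s$, we get
\[
\Theta\partial+\partial\Theta=I_{2^m}\otimes\sum_iM_i\otimes A_iB_i.
\]
The left side has cost at most $8r\alpha2^ms$, which proves the assertion.

By (A3), we may apply this to $A^{(1)},A^{(2)}$, to $A^{(3)},A^{(4)}$, and then to the two products. Thus $(R_i)$ has rate
\[
\lambda=128r^3.
\]
Since a constant term costs nothing, any $s\times s$ matrix with entries of degree at most one in the $R_i$ has cost at most $\lambda s$.

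\subsection{Polynomials of low degree}

Next, let $\Phi$ have at most $s$ rows and columns, with entries that are integer polynomials of degree at most $D\geq1$ in the $R_i$. We claim that
\begin{equation}
\Phi\text{ has cost at most }4D\lambda s.\label{eq:degree}
\end{equation}
The idea is to write many copies of a polynomial as a power of one matrix of degree one, as in the matrix factorizations of Backelin and Herzog \cite{BH}.

Pad $\Phi$ to be $s\times s$. After at most doubling $D$, we may take it to be a power of two with $D\geq2$, and we must then prove the bound $2D\lambda s$. Write
\[
\Phi=\sum_{\mu=1}^{\kappa}M_\mu\otimes U_{\mu,0}\cdots U_{\mu,D-1},
\]
where each $U_{\mu,t}$ is $I$ or one of the $R_i$. The matrices $\tilde M_\mu=\sm0{M_\mu}00$ commute, since all their products vanish. Let $\zeta$ be the companion matrix of $X^{D/2}+1$, so that $\zeta^D=I$. Acting on three separate tensor factors, $\zeta$, the $\tilde M_\mu$, and the $R_i$ generate a commutative ring. In this ring, put $\gamma_{\mu,0}=\tilde M_\mu U_{\mu,0}$, and $\gamma_{\mu,t}=U_{\mu,t}$ for $0<t<D$.

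Define a matrix $W_\mu$ over the ring, with rows and columns labeled by $e\in(\Z/D)^\kappa$. It takes the basis vector $e$ to the one in which $e_\mu$ is increased by $1$, with coefficient
\[
\zeta^{e_1+\cdots+e_{\mu-1}}\,\gamma_{\mu,e_\mu}.
\]
Then $W_\mu^D$ is $\tilde M_\mu U_{\mu,0}\cdots U_{\mu,D-1}$ times the identity, and $W_{\mu'}W_\mu=\zeta W_\mu W_{\mu'}$ for $\mu<\mu'$.

Whenever $yx=\zeta xy$, the coefficient of $x^jy^{D-j}$ in $(x+y)^D$ is the Gaussian binomial coefficient
\[
\prod_{t=1}^{j}\frac{1-X^{D-t+1}}{1-X^t}\in\Z[X],
\]
evaluated at $\zeta$. For $0<j<D$, this polynomial vanishes at the primitive complex $D$th roots of unity, so it is divisible by $X^{D/2}+1$ in $\Z[X]$. Therefore $(x+y)^D=x^D+y^D$, in every characteristic. By induction on $\kappa$,
\[
\Bigl(\sum_\mu W_\mu\Bigr)^{D}=\sum_\mu W_\mu^D=I_{J_0}\otimes\sm0\Phi00,\qquad J_0=D^{\kappa+1}/2.
\]
As a matrix of operators on $E$, the sum $\sum_\mu W_\mu$ has order $2sJ_0$ and entries of degree at most one. Its $D$th power thus has cost at most $2D\lambda sJ_0$, which proves (\ref{eq:degree}).

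\subsection{The full product}

The monomial $R_1\cdots R_m$ has degree $m$, but it can be recovered from a matrix in which high degrees are rare. Let
\[
Z=\bigotimes_{i=1}^m\sm I0{R_i}I,\qquad\Xi=\sm0{-1}10^{\otimes m},
\]
where the Kronecker products are taken over the commutative ring generated by the $R_i$. Since $R_i^2=I$,
\[
\sm I0{R_i}I\sm I{-R_i}0I\sm I0{R_i}I=\sm0{-R_i}{R_i}0.
\]
Hence $Z(\Xi Z\Xi^{-1})Z\,\Xi^{-1}=I_{2^m}\otimes R_1\cdots R_m$, and the cost of $R_1\cdots R_m$ is at most $3\cdot2^{-m}$ times that of $Z$.

View $Z$ as a linear network with vertices $(j,S)$, for $0\leq j\leq m$ and $S\subseteq\{1,\ldots,m\}$. There is an edge of weight $I$ from $(j-1,S)$ to $(j,S)$. If $j\notin S$, there is also an edge of weight $R_j$ from $(j-1,S)$ to $(j,S\cup\{j\})$. The entries of $Z$ are the sums of the weights of the paths from the inputs ($j=0$) to the outputs ($j=m$). The degree of a path's weight is the increase in $|S|$ along it.

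Let $\Delta=\sqrt{m\ln m}$, and \emph{mark} a vertex if $\bigl||S|-m/2\bigr|>\Delta$. By Hoeffding's inequality, the number of marked vertices is at most
\[
(m+1)2^m\cdot2e^{-2\Delta^2/m}\leq2^{m+2}/m\leq2^m.
\]
Cutting each path at its first and last marked vertices gives
\[
Z=Z_0+Z_3Z_2Z_1.
\]
Here $Z_0$ sums the paths with no marked vertex, and $Z_1$ sums those from an input whose only marked vertex is their last. The matrix $Z_2$ sums all paths between marked vertices, and $Z_3$ sums those to an output whose only marked vertex is their first. Paths of length zero are allowed.

The matrices $Z_0$, $Z_1$, and $Z_3$ have at most $2^m$ rows and columns and degree at most $2\Delta+1$. The matrix $Z_2$ has degree at most $m$, but order at most $2^{m+2}/m$. By (\ref{eq:degree}), the cost of $Z$ is at most $4\lambda(6\Delta+7)2^m$. This proves (\ref{eq:cost}).

Since $r=2m^{2/q}$, we have $c=O(m^{1/2+6/q}\sqrt{\log m})$. We now fix $q$ so large that
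\begin{equation}
2c+2r+1\leq\tfrac12m^\theta.\label{eq:gap}
\end{equation}
From here on, $m$, $r$, and $J$ are constants, and we may assume $J\geq2$. We use two instances of the program, and both are built into the machine.

\section{New transposition and WHT\label{sec:new}}

We first apply the program to bits, with $\Gamma$ acting on the addresses. We then apply it to residues modulo a large prime, with $\Gamma'$ acting on the addresses.

\subsection{New transposition}

We show that \emph{any two indices of the same size $Q\geq2$ can be exchanged in time}
\begin{equation}
O(V\log^\theta Q),\label{eq:transpose}
\end{equation}
whatever lies before, between, and after them. This contains part 1 of the theorem. Treating the position within a record as a last index, we may take the records to be single bits, so $\mathbb{K}=\F_2$. Fix a prime $P>q$. By padding, we may assume that $Q=P^\nu$.

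Put $b=\lfloor\nu/(m+2r+1)\rfloor$. If $P^b<J$, then $\nu$ is bounded and (S1) suffices. Otherwise, cut both indices in the same way into $m+2r+1$ pieces of size $P^b$, followed by a remainder of bounded size. Name some of the pieces as follows:
\begin{align*}
\text{earlier index:}&\quad z'_1,\ldots,z'_r,\ h,\ y_1,\ldots,y_m,\ \underbrace{*,\ldots,*}_{r}\\
\text{later index:}&\quad\underbrace{*,\ldots,*}_{r+1},\ x_1,\ldots,x_m,\ z_1,\ldots,z_r.
\end{align*}
Arithmetic on pieces is modulo $P^b$. The vectors $u_i$ make sense there because $P>q$.

To exchange $y_i$ with $x_i$, it suffices to perform
\[
x_i\leftarrow x_i+y_i,\qquad y_i\leftarrow x_i-y_i,\qquad x_i\leftarrow x_i-y_i.
\]
The first and last steps are of type (S2). The middle step, which we call $R_i$, is not. The $R_i$ are commuting involutions, so (A1) holds. Define three more rearrangements, regarded as linear operators on arrays:
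\begin{align*}
X_i:&\quad z\leftarrow z+x_iv_i,\\
Y_i:&\quad y_i\leftarrow u_i\cdot z-y_i,\\
Y'_i:&\quad y_i\leftarrow y_i-u_i\cdot z.
\end{align*}
Because $u_i\cdot v_i=1$, applying $X_i$, then $Y_i$, then $X_i^{-1}$ restores $z$ and replaces $y_i$ by $u_i\cdot z+x_i-y_i$. Thus
\[
R_i=Y'_i\,X_i^{-1}\,Y_i\,X_i.
\]

Let the free operators be bounded compositions of operations (S2), and let a call be the exchange of one $z_k$ with $z'_k$. Then $X_i^{\pm1}$ is free, since $x_i$ precedes $z$. Let $G$ exchange all of $z$ with $z'$, which takes $r$ calls. The conjugates of $Y_i$ and $Y'_i$ by $G$ are free, since $z'$ precedes $y_i$. In each use of (S2), the offset takes $b^{O(1)}$ steps to compute and a block has at least $P^b$ bits, as required. This gives (A2).

For (A3), take $\Omega=\Gamma'$, factored as in (\ref{eq:factor}). For $i\neq j$, the operators $X_i$ and $X_j$ always commute, and $Y_i,Y'_i$ always commute with $Y_j,Y'_j$. If moreover $\Gamma'_{ij}\neq0$, then (\ref{eq:either}) gives $u_i\cdot v_j=u_j\cdot v_i=0$. So $X_j$ leaves $u_i\cdot z$ unchanged and commutes with $Y_i$ and $Y'_i$, and the same holds with $i$ and $j$ interchanged.

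The program needs $J$ arrays. We obtain them by padding the size of $h$ to a multiple of $J$ and splitting on $h\bmod J$. Each has volume at most $2V/J$. No $R_i$ involves $h$, so the program yields the desired result once the arrays are merged and the padding is removed. The whole procedure is shown in Algorithm~\ref{alg:transpose}.

\begin{algorithm}[t]
\begin{algorithmic}
\item[\textbf{function}] $\mathbf{transpose}_\nu$:
\STATE $b\leftarrow\lfloor\nu/(m+2r+1)\rfloor$
\STATE $x_i\leftarrow x_i+y_i$ for $i=1,\ldots,m$
\STATE pad $h$, and split into $J$ arrays by $h\bmod J$
\STATE apply $R_1\cdots R_m$ to all of them by the program of section~\ref{sec:share}, using $\mathbf{transpose}_b$ for each call
\STATE merge the arrays and remove the padding
\STATE $x_i\leftarrow x_i-y_i$ for $i=1,\ldots,m$
\STATE exchange the other $2r+1$ pairs of pieces by $\mathbf{transpose}_b$
\STATE exchange the remainders by (S1)
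\end{algorithmic}
\caption{\label{alg:transpose}New algorithm for exchanging two indices of size $P^\nu$. When $P^b<J$, operation (S1) is used instead.}
\end{algorithm}

To count steps, let $\tau(\nu)$ be the supremum of time divided by volume, over all arrays. The program makes at most $cJ$ calls, whose total volume is at most $2cV$. There are $2r+1$ further calls of volume $V$, and everything else takes $O(V)$ steps. By (\ref{eq:gap}),
\[
\tau(\nu)\leq\tfrac12m^\theta\tau(b)+O(1),\qquad1\leq b\leq\nu/m.
\]
Induction gives $\tau(\nu)=O(\nu^\theta)$, which is (\ref{eq:transpose}).

\subsection{Exclusive-or of indices}

For the rest of this section, records have $w\geq2$ bits, and an array has at most $2^w$ records. Let $x,y,z$ be three indices of size $2^b$, in any order, and let $\oplus$ denote bitwise exclusive-or. We show that \emph{$x\leftarrow x\oplus z$ takes time}
\begin{equation}
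O(Vb^\theta\log w).\label{eq:xor}
\end{equation}
Following \cite{OAImult}, we use integer additions on widely spaced bits and afterwards repair the few errors caused by carries.

First attach to each record its correct destination, which enlarges the volume by a bounded factor. Let $L=\lceil2\log_2w\rceil+5$. There is one round for each residue class of bit positions modulo $L$. In a given round, a bar over an index means that all its bits outside that class are cleared. With $\wedge$ denoting bitwise and, we perform the following eight steps modulo $2^b$, row by row:
\begin{gather*}
y\leftarrow y+\bar x,\qquad x\leftarrow x+\bar y,\qquad y\leftarrow y+\bar x,\\
x\leftarrow x-2(\bar y\wedge\bar z),\\
y\leftarrow y-\bar x,\qquad x\leftarrow x-\bar y,\qquad y\leftarrow y-\bar x,\\
x\leftarrow x+\bar z.
\end{gather*}
For each step, we exchange the target with the least significant of the three indices, apply (S2), and exchange back. An offset takes $O(b)=O(w)$ steps to compute. By (\ref{eq:transpose}), all the rounds together take time (\ref{eq:xor}).

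Cut the indices into digits that start at the selected positions. All digits except the top one have $L$ bits. Call an address \emph{good} for the round if every digit of $x$ and $y$, apart from the top ones, lies in $[5,2^L-6]$. If a record starts the round at a good address, no carry passes between digits, so we can follow one digit at a time.

Let $x_0,y_0,z_0$ be the initial parities of corresponding digits. The first three steps exchange the parities of the digits of $x$ and $y$. The fourth therefore subtracts $2x_0z_0$. It changes no parity, so the next three steps cancel the first three. In the end $y$ is restored, and the digit of $x$ has changed by $z_0(1-2x_0)$. This replaces its lowest bit by $x_0\oplus z_0$ and leaves its other bits alone.

Every round is a bijection of addresses. Hence the fraction of records that start some round at a bad address is at most $20b2^{-L}<1/w$, and all other records reach their destinations. The misplaced records occupy exactly the set of their own destinations. We extract them in one scan, merge-sort them by destination, and put them back into the vacated places in order. Sorting takes $O(w^2)$ steps per misplaced record, or $O(V)$ in all. This proves (\ref{eq:xor}).

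\subsection{Fast WHT from new transposition}

Now let the records be elements of $\mathbb{K}=\F_\wp$, for a given prime $\wp$ with $q<\wp<2^w$. A multiplication in $\F_\wp$ takes $O(w\log^2w)$ steps \cite{SS,BZ}. Write $H=\sm111{-1}$ and $H_\nu=H^{\otimes\nu}$. We show that \emph{the WHT $H_\nu$ can be applied along an index of size $2^\nu$ in time}
\begin{equation}
O(V\nu^\theta\log^2w),\label{eq:wht}
\end{equation}
uniformly in $\wp$.

Put $b=\lfloor\nu/(2m+r+1)\rfloor$. If $2^b<J$, use (S1). Otherwise, cut the index into $b$-bit pieces $x_1,\ldots,x_m$, $y_1,\ldots,y_m$, $z_1,\ldots,z_r$, $h$, and a bounded remainder. A call is $H_b$ along one $z_k$. The free operators are bounded compositions of exclusive-ors of pieces and multiplications by a scalar. Let $G$ be the WHT along all of $z$. Both $G$ and $G^{-1}=2^{-rb}G$ take $r$ calls. Define
\begin{align*}
X_i:&\quad x_i\leftarrow x_i\oplus\textstyle\bigoplus_kv_{i,k}z_k,\\
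F_i:&\quad y_i\leftarrow y_i\oplus\textstyle\bigoplus_ku'_{i,k}z_k,
\end{align*}
and put $Y_i=G^{-1}F_iG$ and $R_i=X_iY_iX_iY_i$. Then (A2) holds.

For the analysis only, pass to the Walsh basis in all the $x_i$ and $y_i$, with frequencies $\xi_i,\eta_i\in\F_2^b$. In this basis, $X_j$ is multiplication by $(-1)^{\sum_kv_{j,k}\,\xi_j\cdot z_k}$, and $Y_i$ is the translation $z_k\leftarrow z_k\oplus u'_{i,k}\eta_i$ of all the $z_k$. So the $X_j$ are commuting involutions, as are the $Y_i$, and
\[
X_jY_i=(-1)^{\Gamma'_{ij}\,\xi_j\cdot\eta_i}\,Y_iX_j.
\]
In particular, $R_i$ is multiplication by $(-1)^{\xi_i\cdot\eta_i}$, which gives (A1). By (\ref{eq:either}), (A3) holds with $\Omega=\Gamma\bmod\wp$. The coefficients of the program are fixed rational numbers reduced modulo $\wp$, so one program serves for all $\wp$.

In the original basis, the entry of $R_i$ between the values $(x,y)$ and $(x',y')$ of $(x_i,y_i)$ is
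\begin{multline*}
2^{-2b}\sum_{\xi,\eta}(-1)^{\xi\cdot\eta+\xi\cdot(x\oplus x')+\eta\cdot(y\oplus y')}\\
=2^{-b}(-1)^{x\cdot y}\,(-1)^{x\cdot y'+y\cdot x'}\,(-1)^{x'\cdot y'}.
\end{multline*}
The middle sign is the WHT along $x_i$ and $y_i$, combined with their exchange. Therefore the WHT along all the $x_i$ and $y_i$ equals
\[
2^{mb}\,\Pi\,\Sigma\,R_1\cdots R_m\,\Sigma,
\]
where $\Pi$ exchanges each $x_i$ with $y_i$, and $\Sigma$ is multiplication by $(-1)^{\sum_ix_i\cdot y_i}$. That sign takes $O(w)$ steps per record.

We apply $R_1\cdots R_m$ by splitting on $h\bmod J$ as before; each part still has at most $2^w$ records. We then transform along $z_1,\ldots,z_r,h$ by $r+1$ further calls, and along the remainder by (S1). By (\ref{eq:gap})--(\ref{eq:xor}), the time per unit volume satisfies
\[
\sigma(\nu)\leq\tfrac12m^\theta\sigma(b)+O(\nu^\theta\log^2w),\qquad1\leq b\leq\nu/m,
\]
and (\ref{eq:wht}) follows by induction.

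\section{Fast multiplication\label{sec:mult}}

It remains to express a cyclic convolution through few WHTs. We first factor a Fourier transform over $\F_\wp$, with $\wp>5$, into WHTs and diagonal matrices alone. The factorization will be applied to indices short enough that all the diagonals can be tabulated.

\subsection{Layers in terms of WHTs}

Consider matrices acting on an index of $k$ bits. A \emph{gate} applies an invertible $2\times2$ matrix along one bit, where the matrix may depend on all the other bits. A \emph{layer} has a set $S$ of target bits. For each value of the bits outside $S$, it applies a Kronecker product of invertible $2\times2$ matrices, one along each bit of $S$. We claim that \emph{every layer is a product of $O(1)$ diagonal matrices and copies of $H_k$.}

Observe that
\[
H\sm1003H\sm2001H=\sm6{10}0{-8}.
\]
By scaling rows and columns, every upper-triangular $2\times2$ matrix with three nonzero entries is a word in diagonal matrices and three copies of $H$. Every invertible upper-triangular matrix is a product of two of these, the second being $\sm1101$ or $\sm1201$. Lower-triangular matrices follow by transposition. Every invertible $2\times2$ matrix is a product of three triangular ones: one row operation makes its first entry nonzero, and then it has an LU factorization. So it can be written as
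\begin{equation}
\Lambda_0H\Lambda_1H\cdots H\Lambda_{18}\label{eq:word}
\end{equation}
with diagonal $\Lambda_j$.

Using (\ref{eq:word}) for every factor of a layer, we write the layer with diagonal matrices and $18$ WHTs along $S$. The WHT along $S$ is itself a Kronecker product of $k$ matrices equal to $H$ or $I_2$. A second use of (\ref{eq:word}) writes it with diagonal matrices and $18$ copies of $H_k$, proving the claim.

Three standard facts supply gates. An invertible diagonal matrix is one gate. The in-place radix-2 FFT of length $2^\ell$, with bit-reversed output, is a product of $\ell$ gates. Finally, by the Bene\v s network \cite{Benes}, every permutation of $\ell$-bit strings is a product of $2\ell-1$ gates, whose sequence of target bits does not depend on the permutation.

\subsection{Short transforms of prime length}

Let $t<2^\ell$ be an odd prime, and suppose that $2^{\ell+1}t$ divides $\wp-1$. Let $\mathcal F_t$ be the matrix of order $2^\ell$ that is a DFT of length $t$ on the first $t$ coordinates and the identity on the rest. We claim that \emph{$I_2\otimes\mathcal F_t$ is a product of $O(\ell)$ gates on $\ell+1$ bits.} Both values of the extra bit carry data, so this bit will not enlarge the array.

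Write $\mathcal S(A)=\sm IA0I$. Then $\mathcal S(A+A')=\mathcal S(A)\mathcal S(A')$. For any diagonal $\Lambda$, the matrix $\mathcal S(\Lambda)$ is a gate on the extra bit, and
\[
\mathcal S(U_1\Lambda U_2)=\sm{U_1}00{U_2^{-1}}\mathcal S(\Lambda)\sm{U_1^{-1}}00{U_2}.
\]
Hence $\mathcal S(A)$ takes $O(\ell)$ gates whenever $A$ is a sum of $O(1)$ terms $U_1\Lambda U_2$ in which $U_1$ and $U_2$ take $O(\ell)$ gates. The same is true of the lower block-triangular version.

The matrix $\mathcal F_t$ is such a sum. The identity (\ref{eq:bluestein}) holds over $\F_\wp$, with exponents halved modulo $t$. It writes $\mathcal F_t$ as $\Lambda B\Lambda$ plus a diagonal matrix, where $B$ is Toeplitz of order $2^\ell$ and $\Lambda$ is diagonal. Now $\Lambda$ is a sum of two invertible diagonal matrices, and $B$ is the sum of a circulant and a skew-circulant matrix. The FFT diagonalizes the former, and also the latter after a diagonal scaling. The same argument applies to $-\mathcal F_t^{-1}$.

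Abbreviating $\mathcal F_t$ to $\mathcal F$, we have
\[
\sm{\mathcal F}00{\mathcal F}=\sm0{-\mathcal F^2}I0\sm I{\mathcal F}0I\sm I0{-\mathcal F^{-1}}I\sm I{\mathcal F}0I.
\]
The square of a DFT is a multiple of a permutation matrix. So the first factor on the right is a diagonal matrix times a permutation matrix, and it too takes $O(\ell)$ gates.

\subsection{Long cyclic transforms}

Let $t_1,\ldots,t_d$ be distinct odd primes, where $d\geq2$, $t_i<2^{\ell_i}$, and $\ell_i\in\{\ell,\ell+1\}$. Put $T=t_1\cdots t_d$, $T_i=t_1\cdots t_{i-1}$, and $\nu=\sum_i\ell_i$. Suppose that $2^{\ell+2}T$ divides $\wp-1$.

Write $k\in\{0,\ldots,T-1\}$ as $\sum_ik_iT_i$ with $0\leq k_i<t_i$. Store element $k$ of a sequence at the $\nu$-bit address $(k_d,\ldots,k_1)$, and fill the other addresses with zeros. This keeps the sequence in its natural order.

As in the prime-factor algorithm \cite{Good}, the map $k\mapsto(T_i^{-1}k\bmod t_i)_i$ is a group isomorphism from $\Z/T$ to $\prod_i\Z/t_i$. In terms of digits, it is the simultaneous substitution
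\begin{equation}
k_i\leftarrow k_i+\sum_{j<i}T_i^{-1}T_jk_j\bmod t_i.\label{eq:crt}
\end{equation}
We carry it out by halving. For an interval $\mathcal I$ of subscripts, let $\pi_{\mathcal I}$ be the substitution (\ref{eq:crt}) with both $i$ and $j$ restricted to $\mathcal I$. It is triangular, hence bijective. Let $\mathcal I_1$ and $\mathcal I_2$ be the lower and upper halves of $\mathcal I$. To perform $\pi_{\mathcal I}$, we perform $\pi_{\mathcal I_1}$ and $\pi_{\mathcal I_2}$ in parallel, and then add to each digit in $\mathcal I_2$ the terms with $j\in\mathcal I_1$. These terms are functions of the \emph{current} digits in $\mathcal I_1$, because $\pi_{\mathcal I_1}$ is invertible.

Thus (\ref{eq:crt}) takes $\lceil\log_2d\rceil$ stages. In each stage, certain target digits undergo permutations that depend only on digits that are not targets. (A target is left alone if it, or a digit on which it depends, is out of range.) Running one Bene\v s network per target, side by side, performs a stage in $O(\ell)$ layers.

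Let $\mathcal T$ be this rearrangement followed by $\bigotimes_i\mathcal F_{t_i}$. It takes cyclic convolution of length $T$ to pointwise multiplication, and it preserves the zeros of the padding. Give each digit one extra bit, and run the gates for the $d$ matrices $I_2\otimes\mathcal F_{t_i}$ side by side. This takes $O(\ell)$ more layers, and the inverse of a layer is a layer.

We conclude that \emph{$I_{2^d}\otimes\mathcal T$ and its inverse are products of $O(\ell\log d)$ diagonal matrices and copies of $H_{\nu+d}$.} The extra bits may stand on either side of the others. Every step above is constructive, so all the diagonals can be tabulated in $(2^\nu\wp)^{O(1)}$ steps, with an absolute exponent.

\subsection{Multiplying integers}

We need two facts about primes. For all large $x$, there is a prime in $(x,x+x^{2/3}]$ \cite{Ingham}. Also, the least prime in any invertible residue class modulo $a\geq2$ is $a^{O(1)}$, with an absolute exponent \cite{Linnik}. As in \cite{DKSS}, we keep the primes small by using a fixed number $g\geq2$ of variables. The constant $g$ is chosen below.

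Let $n$ be large; the finitely many remaining sizes are handled by the schoolbook method. Cut each factor into $K=\lceil n/\beta\rceil$ chunks of $\beta=\lceil\log_2n\rceil$ bits, and put
\[
\nu=\Bigl\lceil\frac{\log_2K}{g}\Bigr\rceil+2,\qquad\ell=\lceil7\log_2\nu\rceil,\qquad d=\lfloor\nu/\ell\rfloor.
\]
Since $d\geq\ell$, we can choose $\ell_i\in\{\ell,\ell+1\}$ with sum $\nu$. Since $2^\ell\geq8d^6$, the first fact gives distinct primes $t_i$ with
\[
\Bigl(1-\frac1{2d}\Bigr)2^{\ell_i}\leq t_i<2^{\ell_i}.
\]
Their product satisfies $2^{\nu-1}\leq T<2^\nu$.

Put $T'=2^{\ell+2}T$. For $j=1,\ldots,4g$, let $\wp_j$ be the least prime congruent to $1+jT'$ modulo $(T')^2$. These primes are distinct, exceed $T$, and are congruent to $1$ modulo $T'$. By the second fact, they are at most $2^{O(\nu)}$. For each of them, finding it by trial division and building the tables for $\mathcal T^{\pm1}$ takes $2^{O(\nu)}$ steps. The constants in both exponents are absolute. We fix $g$ so large that this preparation takes $O(n)$ steps and that every $\wp_j<2^w$, where $w=g\nu$.

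Write the position of each chunk with $g$ digits in base $2^{\nu-2}$. This turns the two factors into polynomials in $g$ variables, with the chunks as coefficients. Their product has degree less than $2^{\nu-1}\leq T$ in each variable, so it equals their cyclic convolution on $(\Z/T)^g$. Its coefficients are less than
\[
K2^{2\beta}\leq K^4\leq T^{4g}<\wp_1\cdots\wp_{4g},
\]
so it suffices to compute that convolution modulo each $\wp_j$.

Store each polynomial in an array with $g$ indices of $\nu$ bits, each laid out as in the previous subsection. The chunks are already in the right order, so one scan, guided by a table of the addresses in range, inserts the zeros. The array has $2^w\leq8^gK$ records of $w$ bits. Its volume is therefore $O(n)$, and (\ref{eq:wht}) applies to it.

Apply $\mathcal T$ along each of the $g$ indices, borrowing the $d$ extra bits from an adjacent index. Multiply the two transformed arrays record by record, and apply $\mathcal T^{-1}$ along each index. A diagonal matrix is applied by reading its table once for each value of the more significant indices, in $O(n\log^2w)$ steps altogether. There are $O(\ell\log d)=O((\log\log n)^2)$ diagonals and WHTs, so by (\ref{eq:wht}) the time is
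\begin{equation}
O\bigl(n\log^\theta n\,(\log\log n)^4\bigr).\label{eq:final}
\end{equation}

Finally, remove the padding and recover the integer coefficients by the Chinese remainder theorem, in $O(n\log^2w)$ steps. Split the result into $2^g$ arrays, according to which of the $g$ exponents are at least $2^{\nu-2}$. Within each array, consecutive coefficients have place values in the ratio $2^\beta$, so one scan with carries turns it into an integer. The desired product is the sum of $2^g$ shifts of these integers, which takes $O(n)$ more steps.

Since $\theta<1/2+\varepsilon$, the bound (\ref{eq:final}) proves part 2 of the theorem, and part 3 follows by section~\ref{sec:dft}.

\section{Conclusion}

We have shown that the exponent $1/2$ of the arithmetic count can be approached even when all data movement is charged. Transposition, integer multiplication, and the DFT, DCT, and DST each take $O(n\log^{1/2+\varepsilon}n)$ steps on tapes. No accuracy is lost along the way, because the recursions are exact and rounding occurs only in section~\ref{sec:dft}. By the standard reductions \cite{BZ}, the same bound holds for division and square roots of $n$-bit numbers, and $O(n\log^{3/2+\varepsilon}n)$ holds for greatest common divisors and for $n$ bits of $\pi$.

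This method cannot go below $1/2$ for the WHT. If a program with rational coefficients satisfied (\ref{eq:gap}) for some $\theta<1/2$, our WHT recursion would give linear circuits of size $O(N\log^\theta N)$, contrary to the lower bound of \cite{OAIexp}. That lower bound does not cover arbitrary operations on bits, however, and we do not know whether multiplication requires $\Omega(n\sqrt{\log n})$ steps. Nor do we know whether $O(n\sqrt{\log n})$ steps suffice. It would also be of interest to find smaller versions of the construction in section~\ref{sec:share}, since any practical use would require far fewer arrays than our $J$.

\begin{thebibliography}{99}

\bibitem{Shao} X.~Shao and S.~G. Johnson, ``Type-II/III DCT/DST algorithms with reduced number of arithmetic operations,'' arXiv:cs/0703150, 2007.

\bibitem{JF} S.~G. Johnson and M.~Frigo, ``A modified split-radix FFT with fewer arithmetic operations,'' \emph{IEEE Trans. Signal Processing}, vol.~55, no.~1, pp.~111--119, 2007.

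\bibitem{AR} J.~Alman and K.~Rao, ``Faster Walsh--Hadamard and discrete Fourier transforms from matrix non-rigidity,'' arXiv:2211.06459, 2022.

\bibitem{OAIdft} OpenAI, ``An explicit power saving for the exact discrete Fourier transform,'' preprint, github.com/openai/math, Sept. 2026.

\bibitem{OAIexp} OpenAI, ``The logarithmic exponent of finite Fourier transforms,'' preprint, Nov. 2026.

\bibitem{Alman1} J.~Alman, ``Optimal-size linear circuits for the Walsh--Hadamard transform and all finite abelian Fourier transforms,'' preprint, 2026.

\bibitem{Alman2} J.~Alman, ``Exact DFT in $O(n\sqrt{\log n})$ for all positive lengths,'' 2026.

\bibitem{Ye} L.~Ye, ``Depth--size tradeoffs for the Walsh--Hadamard transform,'' arXiv:2612.27217, 2026.

\bibitem{OAImult} OpenAI, ``Integer multiplication below $n\log n$,'' preprint, github.com/openai/math, Sept. 2026.

\bibitem{YaoLiu} Z.~Yao and S.~Liu, ``A numerical refinement of an exact discrete Fourier transform bound,'' arXiv:2611.01257, 2026.

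\bibitem{SS} A.~Sch\"onhage and V.~Strassen, ``Schnelle Multiplikation gro{\ss}er Zahlen,'' \emph{Computing}, vol.~7, pp.~281--292, 1971.

\bibitem{Furer} M.~F\"urer, ``Faster integer multiplication,'' \emph{SIAM J. Computing}, vol.~39, no.~3, pp.~979--1005, 2009.

\bibitem{HH} D.~Harvey and J.~van der Hoeven, ``Integer multiplication in time $O(n\log n)$,'' \emph{Ann. of Math.}, vol.~193, no.~2, pp.~563--617, 2021.

\bibitem{HHtr} D.~Harvey and J.~van der Hoeven, ``Integer multiplication is at least as hard as matrix transposition,'' preprint, 2025.

\bibitem{FW} P.~Frankl and R.~M. Wilson, ``Intersection theorems with geometric consequences,'' \emph{Combinatorica}, vol.~1, pp.~357--368, 1981.

\bibitem{Alon} N.~Alon, ``The Shannon capacity of a union,'' \emph{Combinatorica}, vol.~18, pp.~301--310, 1998.

\bibitem{Bluestein} L.~I. Bluestein, ``A linear filtering approach to the computation of discrete Fourier transform,'' \emph{IEEE Trans. Audio Electroacoust.}, vol.~18, no.~4, pp.~451--455, 1970.

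\bibitem{Schoenhage} A.~Sch\"onhage, ``Asymptotically fast algorithms for the numerical multiplication and division of polynomials with complex coefficients,'' in \emph{Proc. EUROCAM}, pp.~3--15, 1982.

\bibitem{BH} J.~Backelin and J.~Herzog, ``On Ulrich-modules over hypersurface rings,'' in \emph{Commutative Algebra}, MSRI Publ., vol.~15, pp.~63--68, Springer, 1989.

\bibitem{BZ} R.~P. Brent and P.~Zimmermann, \emph{Modern Computer Arithmetic}. Cambridge Univ. Press, 2010.

\bibitem{Benes} V.~E. Bene\v s, \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.

\bibitem{Good} I.~J. Good, ``The interaction algorithm and practical Fourier analysis,'' \emph{J. Roy. Statist. Soc. B}, vol.~20, pp.~361--372, 1958.

\bibitem{Ingham} A.~E. Ingham, ``On the difference between consecutive primes,'' \emph{Quart. J. Math.}, vol.~8, pp.~255--266, 1937.

\bibitem{Linnik} Yu.~V. Linnik, ``On the least prime in an arithmetic progression, I and II,'' \emph{Mat. Sbornik}, vol.~15, pp.~139--178 and 347--368, 1944.

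\bibitem{DKSS} A.~De, P.~P. Kurur, C.~Saha, and R.~Saptharishi, ``Fast integer multiplication using modular arithmetic,'' \emph{SIAM J. Computing}, vol.~42, no.~2, pp.~685--699, 2013.

\end{thebibliography}

\end{document}
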